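\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CH}{{\rm CH}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\Spec}{{\rm Spec\,}}
\newcommand{\divf}{{\rm div}}
\newcommand{\Nrd}{{\rm Nrd}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}

\begin{document}
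\title[Finiteness of 0-cycles over global fields]
{Finiteness of the 0-cycle group of homogeneous fibrations over global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{quote}\emph{Abstract.}
Let $X$ be a smooth projective variety over a global field, with a 0-cycle of
degree one. Suppose that $X$ is birational to an iterated fibration in
homogeneous spaces of connected linear algebraic groups. Conic, quadric and
Severi-Brauer bundles over a projective space of any dimension are examples.
In characteristic $p>0$, we show that the group $A_0(X)$ of 0-cycles of degree
zero modulo rational equivalence is finite up to $p$-primary torsion.
Over a number field, we show that only finitely many classes in $A_0(X)$ are
everywhere locally trivial. Both results follow from a finiteness criterion
which involves only fields of cohomological dimension one.
\end{quote}
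\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}
The Mordell-Weil theorem says that the Chow group of 0-cycles on a curve over a
global field is finitely generated. The same is expected for every smooth
projective variety $X$, as a part of the finite generation conjectures of
Bass and Bloch. If $X$ is geometrically rationally connected, the subgroup
$A_0(X)\subset \CH_0(X)$ of classes of degree zero has finite exponent. The
conjecture then predicts that $A_0(X)$ is finite. In particular, the kernel of
the localization map
\begin{equation}\label{eqn:loc}
A_0(X)\to \prod_v A_0(X_{\wh{k}_v})
\end{equation}
should be finite. We refer to \cite{CT95} for an account of this circle of
questions.

For geometrically rational surfaces, the finiteness of $A_0(X)$ comes from the
work of Bloch \cite{Bloch81}, Colliot-Th\'el\`ene and Sansuc \cite{CTS} and
Colliot-Th\'el\`ene \cite{CT83}. There are finiteness theorems for various
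fibrations in conics, quadrics and Severi-Brauer varieties over a curve, due to
Gros \cite{Gros}, Colliot-Th\'el\`ene and Skorobogatov \cite{CTSk}, Parimala
and Suresh \cite{PS} and Frossard \cite{Fr98}. Their proofs describe the relative
Chow group by means of rational functions on the base, and so they need the base
to be a curve. To our knowledge, the finiteness of the kernel
of \eqref{eqn:loc} has remained open even for conic bundles over $\P^2$.

Much more is known about the image of \eqref{eqn:loc}. Over number fields, Harpaz
and Wittenberg proved a fibration theorem for the Brauer-Manin obstruction on
0-cycles \cite{HW16} and settled the case of homogeneous spaces \cite{HW20}.
In positive characteristic, Tian and Xu \cite{TX} have recently proven the
integral Tate conjecture for 1-cycles on separably rationally connected
fibrations over curves. These theorems produce 0-cycles. The purpose of this
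paper is to produce rational equivalences between 0-cycles, for fibrations in
homogeneous spaces over a base of any dimension.

\subsection{The main results}
We say that a variety $X$ over a field $k$ is an {\sl iterated homogeneous
fibration} if there is a chain $k=K_0\subset K_1\subset\cdots\subset K_n=k(X)$ in
which each $K_{i+1}$ is the function field of a $K_i$-variety of one of the
following types.
\begin{enumerate}
\item[(a)] A homogeneous space of a smooth connected linear algebraic group. The
stabilizers need not be connected.
\item[(b)] A smooth projective geometrically rational surface with a 0-cycle of
degree one.
\end{enumerate}
This is a birational notion, so it imposes no condition on the degenerate fibers.

\begin{thm}\label{thm:Intro-1}
Let $k$ be a global field and let $X$ be a smooth projective iterated homogeneous
fibration over $k$ which has a 0-cycle of degree one.
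\begin{enumerate}
\item If $k$ has characteristic $p>0$, then $A_0(X)$ is the direct sum of a finite
group and a $p$-primary group of finite exponent.
\item If $k$ is a number field, then the kernel of \eqref{eqn:loc} is finite.
\item If $k$ is a number field and $l$ is a prime such that
$A_0(X_{\wh{k}_v})\{l\}$ is finite for all $v\mid l$, then $A_0(X)\{l\}$ is finite.
\end{enumerate}
\end{thm}

We deduce this from a general criterion. Call a field {\sl $l$-free} if it is
perfect, its characteristic is not $l$, and its absolute Galois group is a free
pro-$l$ group (possibly trivial). Such a field has cohomological dimension at most
one.

\begin{thm}\label{thm:Intro-2}
Let $X$ be a smooth projective geometrically integral variety over a global
field $k$ and let $l\neq{\rm char}(k)$ be a prime. Assume that $X$ has a 0-cycle
of degree prime to $l$, and that $A_0(X_F)\otimes\Z_{(l)}=0$ for every $l$-free
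field $F\supset k$. Then there is a finite set $S$ of places of $k$ such that
\[
A_0(X)\{l\}\to\bigoplus_{v\in S}A_0(X_{\wh{k}_v})
\]
has finite kernel. If moreover $A_0(X_{\wh{k}_v})\{l\}$ is finite for all places
$v$ of residue characteristic $l$, then $A_0(X)\{l\}$ is finite.
\end{thm}

These results do not settle the conjecture for all rationally connected
varieties. We also do not control the $p$-primary torsion in characteristic $p$,
and over number fields we do not prove the local finiteness assumed in
Theorem~\ref{thm:Intro-1}(3).

\subsection{Applications}
Theorem~\ref{thm:Intro-1} applies to smooth projective models of Severi-Brauer
bundles over $\P^n$, of varieties given by norm equations
$N_{L/k}(z)=P(t_1,\ldots,t_n)$, and of the quotients $GL_n/G$ with $G$ finite,
whenever these have a 0-cycle of degree one. For quadric bundles only the prime
$2$ matters, and we obtain the following.

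\begin{cor}\label{cor:Intro-3}
Let $k$ be a global field of characteristic different from $2$. Let $X$ be a
smooth projective variety over $k$ with a 0-cycle of degree one. Assume that
$k(X)$ is obtained from $k$ by repeatedly taking the function field of a smooth
quadric of positive dimension. Then $A_0(X)$ is finite in each of the following
cases.
\begin{enumerate}
\item $k$ has positive characteristic.
\item $k$ is a number field, and at every place above $2$, $X$ has a smooth
projective model with separably rationally connected special fiber.
\end{enumerate}
\end{cor}

The assumption on $k(X)$ holds for every conic or quadric bundle over $\P^n$ with
smooth generic fiber.

\subsection{Outline of proofs}
An $l$-free field can be built from $k(X)$ by taking extensions of degree prime to
$l$ and function fields of Severi-Brauer varieties. Under the hypothesis of
Theorem~\ref{thm:Intro-2}, the generic point of $X$ therefore becomes equivalent
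to a constant cycle on a finite tower of such extensions. As in the decomposition
of the diagonal of Bloch and Srinivas \cite{BS}, a 0-cycle of degree zero on $X$
vanishes if it lifts to the top of the tower. We show that, at each step of the
tower, the locally divisible 0-cycles lift up to a finite obstruction
(Theorem~\ref{thm:lift}).

When the base of a step is a curve, this lifting is done in \S~\ref{sec:lift} by a
variant of the arguments of Salberger \cite{Sal}, Colliot-Th\'el\`ene and
Swinnerton-Dyer \cite{CTSD}, Colliot-Th\'el\`ene \cite{CT00} and Frossard
\cite{Fr03}. The obstruction has one component for each degenerate fiber. The main
point is the reduction to this case, in \S~\ref{sec:curve}. We place any finite
number of 0-cycles on a single curve, in such a way that they stay locally
divisible on the curve and the number of degenerate fibers is independent of the
cycles. In \S~\ref{sec:dim-one}, we check that iterated homogeneous fibrations
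satisfy the hypothesis of Theorem~\ref{thm:Intro-2}. The proofs are completed in
\S~\ref{sec:final}.

\subsection{Notations}
We fix a prime $l$, invertible in all fields under consideration, and set
$\Lambda=\Z_{(l)}$. The $l$-primary torsion subgroup of an abelian group $A$ is
written $A\{l\}$, and the group of 0-cycles on a scheme $U$ is written $Z_0(U)$.
For a divisor $\Delta$ on a curve, $L(\Delta)$ is the space of rational functions
$f$ with $\divf(f)+\Delta\ge0$.

If $v$ is a place of a global field $k$, then $\wh{k}_v$ is the completion and
$k_v$ is the algebraic closure of $k$ in $\wh{k}_v$. For finite $v$, the field
$k_v$ is the henselization and $\sO_v$ is its valuation ring. We write
$U_v=U\otimes_k k_v$. Points over finite extensions of $k_v$ carry the $v$-adic
topology, in which smooth morphisms have local sections.

\section{Review of 0-cycle groups and Severi-Brauer towers}\label{sec:review}
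In this section, we recall a version of the Chow group which is covariant for
all morphisms. We then construct the towers used in the rest of the paper.

\subsection{0-cycles on open varieties}
Let $U$ be a separated scheme of finite type over a field $F$. Let $C$ be a regular
projective integral curve over $F$, let $C^\circ\subset C$ be a dense open subset,
let $\varphi\colon C^\circ\to U$ be a morphism, and let $f\in F(C)^\times$ have its
divisor supported in $C^\circ$. We call $\varphi_*\divf(f)$ a {\sl relation}. We let
$C_0(U)$ be the quotient of $Z_0(U)\otimes\Lambda$ by the submodule generated by the
relations. This group is covariant in $U$, and it has a degree map to $\Lambda$.

\begin{lem}\label{lem:basic}
The following hold.
\begin{enumerate}
\item A finite flat map $g\colon U'\to U$ of degree $n$ induces
$g^*\colon C_0(U)\to C_0(U')$, and $g_*g^*=n$.
\item If $U$ is regular and $U'\subset U$ is a dense open subset, then
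$C_0(U')\to C_0(U)$ is surjective.
\item If $U$ is a dense open subset of a smooth projective variety $Y$, then
$C_0(U)\xrightarrow{\simeq}\CH_0(Y)\otimes\Lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
The flat pull-back of $\varphi_*\divf(f)$ is the sum, with multiplicities, of the
relations defined by $f$ on the normalized components of $C^\circ\times_UU'$. This
gives (1). For (2), pass through a closed point $x\in U$ a curve which is regular at
$x$ and meets $U'$. On its regular projective model, choose a function with a simple
zero at $x$ and with no other zero or pole outside $U'$.

For (3), let $d=\dim Y$ and $D=Y\setminus U$. By the moving lemma for smooth
projective varieties (\cite{Bloch86}, \cite[Part~I, Theorem~II.3.5.14]{Levine}),
$\CH_0(Y)$ is computed by the subcomplex of the cubical cycle complex
$z^d(Y,\bullet)$ whose cycles meet properly the products of $D$ with all faces.
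In degree zero this subcomplex is $Z_0(U)$. In degree one it is generated by curves
whose boundaries are relations in the above sense.
\end{proof}

By (1), there are base change maps on $C_0$ for algebraic field extensions. For
a finite extension of degree prime to $l$, the base change map is split injective.

\subsection{Towers}
A {\sl tower} over a field $F_0$ is a chain $F_0\subset F_1\subset\cdots\subset F_s$
in which each step is of one of two kinds. In a {\sl finite step}, $F_{i+1}/F_i$ is
finite of degree prime to $l$. In a {\sl Severi-Brauer step}, $F_{i+1}$ is the
function field of the Severi-Brauer variety of a central simple $F_i$-algebra of
degree $l$. The construction in the next lemma goes back to Merkurjev; see also
\cite{Ducros}.

\begin{lem}\label{lem:closure}
Every field $F_0$ has an $l$-free extension $\Omega$ which is a filtered union of
top fields of towers over $F_0$.
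\end{lem}
\begin{proof}
We apply two operations alternately, and let $\Omega$ be the union of the resulting
fields. The first passes to a maximal algebraic extension all of whose finite
subextensions have degree prime to $l$. The second passes to the free composite of
the function fields of the Severi-Brauer varieties of all algebras of degree $l$.
Polynomials and algebras are defined over finitely generated subextensions. It
follows by induction that every finite subset of $\Omega$ lies in a subfield which
is the top of a tower.

Every finite extension of $\Omega$ has degree a power of $l$. Hence $\Omega$ is
perfect, it contains $\mu_l$, and its absolute Galois group $G$ is pro-$l$. All
symbol algebras of degree $l$ over $\Omega$ are split. The Merkurjev-Suslin theorem
\cite{MS} gives $H^2(G,\Z/l)=0$, so $G$ is free.
\end{proof}

\begin{lem}\label{lem:Gabber}
Let $F_0$ be finitely generated over a field $k$. The top field of any tower over
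$F_0$ embeds over $F_0$ in the top field of a tower with the following property.
Each Severi-Brauer step starts from the function field of a smooth projective
geometrically integral variety over a finite extension of $k$.
\end{lem}
\begin{proof}
By Gabber's theorem \cite[Theorem~2.1]{IT}, a finitely generated extension of $k$
has a finite extension of degree prime to $l$ which is such a function field. We
insert such an extension before each Severi-Brauer step. The later steps can be
transported along any field extension $F_i\subset F_i'$. This is clear for a
Severi-Brauer step. For a finite step, some residue field of
$F_{i+1}\otimes_{F_i}F'_i$ has degree prime to $l$ over $F_i'$.
\end{proof}

Let $F_0$ be finitely generated over $k$. A {\sl model} of a tower is a sequence
$U_s\to\cdots\to U_0$ of regular integral affine $k$-schemes of finite type with
function fields $F_i$, subject to the following conditions. For a finite step,
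$U_{i+1}\to U_i$ is finite and flat. For a Severi-Brauer step, $U_{i+1}$ is an open
subset, meeting every fiber, of the Severi-Brauer scheme of an Azumaya algebra of
degree $l$ on $U_i$.

Models exist, and each $U_i$ can be taken inside any given variety with function
field $F_i$. To see this, we treat the steps from the top down. At each one we
shrink $U_i$ until the condition holds, and replace the higher terms by the inverse
images of the new $U_i$.

\section{0-cycles over fields of dimension one}\label{sec:dim-one}
Throughout this section, $F$ is an $l$-free field. It is infinite, its finite
extensions are $l$-free, and its Brauer group vanishes. Our aim is to compute
the 0-cycle group of an iterated homogeneous fibration over $F$.

\begin{defn}\label{defn:trivial}
A smooth geometrically integral $F$-variety $U$ is {\sl $C_0$-trivial} if
$\deg\colon C_0(U')\to\Lambda$ is an isomorphism for every dense open $U'\subset U$.
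\end{defn}

By Lemma~\ref{lem:basic}(2), it is enough to consider sufficiently small $U'$. In
particular, this is a birational property. Affine space has it, because a closed
point $x$ is joined to a rational point by a line over $F(x)$.

We shall also use the following descent property. Let $g\colon V\to U$ be a dominant
map of smooth geometrically integral varieties. Suppose that its fibers over the
closed points of a dense open subset have 0-cycles of degree prime to $l$. If $V$ is
$C_0$-trivial, then so is $U$, since $C_0(g^{-1}U')\to C_0(U')$ is surjective for
small $U'$.

\subsection{Severi-Brauer schemes}
\begin{lem}\label{lem:SB}
Let $U$ be a smooth $F$-variety and let $W\to U$ be the Severi-Brauer scheme of an
Azumaya algebra $A$ of degree $l$. Let $W'\subset W$ be an open subset which meets
every fiber. Then there is a homomorphism $s\colon C_0(U)\to C_0(W')$ which sends
each closed point $u$ to an $F(u)$-rational point of $W'_u$.
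\end{lem}
\begin{proof}
The fiber $W'_u$ is a dense open subset of $\P^{l-1}_{F(u)}$. So its rational points
all have the same class $s(u)$, and a closed point $y\in W'_u$ has class
$[F(y):F(u)]\,s(u)$. We have to show that $s$ kills a relation $\varphi_*\divf(f)$.

Let $E=F(C)$. We claim that there are a finite extension $E'/E$ which splits $A_E$
and an element $a\in E'^\times$ of norm $f$ which is a unit at all places above
$C\setminus C^\circ$. If $A_E$ is split, we take $E'=E$. Suppose that $A_E$ is a
division algebra. By \cite[Theorem~12.2]{MS}, $f$ is a reduced norm if and only if
$(f)\cup[A_E]=0$ in $H^3(E,\mu_l^{\otimes2})$. This group is zero, so $f=\Nrd(a)$
for some $a\in A_E^\times$.

Let $x\in C\setminus C^\circ$, with completion $E_x$. If $A_{E_x}$ is a division
algebra, the reduced characteristic polynomial of $a$ is integral at $x$, because $f$
is a unit there. If $A_{E_x}$ is split, then $a^{-1}\,{\rm diag}(f,1,\ldots,1)$ is a
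product of commutators in $GL_l(E_x)$. We approximate the entries of these commutators
by elements of $A_E^\times$, simultaneously at all such $x$, and multiply $a$ by the
resulting product. This preserves $\Nrd(a)$ and makes the reduced characteristic
polynomial integral at every $x\in C\setminus C^\circ$. Any maximal subfield $E'$
containing $a$ now satisfies the claim.

Let $C'$ be the normalization of $C$ in $E'$. The pull-back of $W$ to the inverse
image of $C^\circ$ in $C'$ is generically split, so it is a projective bundle. It has
a rational section which lands in $W'$ on a dense open subset containing the
support of $\divf(a)$. The image of $\divf(a)$ under this section is a relation on
$W'$, and its class is $s(\varphi_*\divf(f))$.
\end{proof}

\subsection{A fibration theorem}
\begin{prop}\label{prop:fibration}
Let $V\to U$ be a smooth surjective map of smooth geometrically integral
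$F$-varieties. Assume that $U$ is $C_0$-trivial. Assume also that $V_u$ is
$C_0$-trivial over $\Omega$ for every $l$-free $\Omega\supset F$ and every
$u\in U(\Omega)$. Then $V$ is $C_0$-trivial.
\end{prop}
\begin{proof}
Let $V'\subset V$ be a dense open subset. By Lemma~\ref{lem:basic}(2), we are free to
shrink $U$ and to replace $V'$ by the inverse image. We can thus assume that
$V'\to U$ is surjective.

Let $\Omega\supset F(U)$ be as in Lemma~\ref{lem:closure}. Over $\Omega$, the generic
fiber of $V'$ has a 0-cycle of degree prime to $l$, and hence a rational point. This
point is defined over the top of a tower. After shrinking $U$, we get a model
$U_s\to\cdots\to U_0=U$ and a $U$-morphism $U_s\to V'$. We use Lemma~\ref{lem:SB}
for the Severi-Brauer steps and $\deg(g)^{-1}g^*$ for the finite steps. This gives a
homomorphism $s\colon C_0(U)\to C_0(V')$ such that each $s(u)$ comes from a 0-cycle on
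$V'_u$ of degree one over $F(u)$.

Since $V_u$ is $C_0$-trivial, every closed point of $V'_u$ is a multiple of $s(u)$ in
$C_0(V')$. So $s$ is surjective. It preserves degrees, and $C_0(U)\simeq\Lambda$. It
follows that $\deg\colon C_0(V')\to\Lambda$ is an isomorphism.
\end{proof}

\subsection{Homogeneous spaces}
The treatment of disconnected stabilizers below is in the spirit of the d\'evissages
in \cite{HW20} and \cite{ILA}.

\begin{prop}\label{prop:homog}
A homogeneous space $U$ of a smooth connected linear algebraic group $G$ over $F$ is
$C_0$-trivial.
\end{prop}
\begin{proof}
Over a perfect field of dimension at most one, every homogeneous space of a connected
linear group has a rational point. This is due to Steinberg and Springer
\cite[Chap.~III, \S\S~2.3--2.4]{Serre}. In particular, $G$ has a Borel subgroup, and
so it is birational to the product of an affine space and a torus. A torus is the
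quotient of a quasi-trivial torus by a torus. Hence $G$ is dominated by a rational
variety in such a way that the general fibers are torsors under a torus. These fibers
have rational points, so $G$ is $C_0$-trivial by descent.

Write $U=G/H$. We use induction on the number of geometric components of $H$, for all
$l$-free fields at once. The pro-$l$ Galois group of $F$ fixes some Sylow
$l$-subgroup of $\pi_0(H)$, since the number of these subgroups is prime to $l$. Let
$H_1$ be its inverse image in $H_{\rm red}$. The map $G/H_1\to G/H$ is finite and flat
of degree prime to $l$. By descent, we can assume that $H$ is smooth and that
$\pi_0(H)$ is an $l$-group.

If $H$ is connected, the closed fibers of $G\to G/H$ have rational points, and we
conclude by descent. Otherwise, the Galois group fixes a nonzero element of
${\rm Hom}(\pi_0(H),\Z/l)$. This gives a surjection $H\to\mu_l$, whose kernel we call
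$H_2$. Let $V=(G\times\G_m)/H$, where $H$ acts on $\G_m$ through $\mu_l$. The fibers of
$V\to\G_m/\mu_l\simeq\G_m$ are homogeneous spaces of $G$ with geometric stabilizer
$H_2$. By induction and Proposition~\ref{prop:fibration}, $V$ is $C_0$-trivial. As
$V\to G/H$ is a $\G_m$-torsor, so is $G/H$.
\end{proof}

\begin{thm}\label{thm:dim-one}
Let $X$ be a smooth projective iterated homogeneous fibration over a field $k$. Then
$A_0(X_F)\otimes\Lambda=0$ for every $l$-free field $F\supset k$.
\end{thm}
\begin{proof}
A smooth projective geometrically rational surface with a 0-cycle of degree one over a
perfect field of cohomological dimension at most one has $A_0=0$ \cite{CT83}. Over an
$l$-free field, it is therefore $C_0$-trivial by Lemma~\ref{lem:basic}(3). The chain of
fields which defines $X$ spreads out to a sequence of smooth surjective morphisms, all of
whose fibers are birational to varieties of type (a) or (b). We now apply
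Propositions~\ref{prop:homog} and~\ref{prop:fibration}, followed by
Lemma~\ref{lem:basic}(3).
\end{proof}

\section{Curves through locally divisible 0-cycles}\label{sec:curve}
From now on, $k$ is a global field. In this section, $M$ is a power of $l$. We show
that 0-cycles which are divisible by $M$ at finitely many places can be moved to a curve
on which they have the same property. We shall work on the product of the given variety
with $\P^1$, a device used for 0-cycles by Liang \cite{Liang}.

\subsection{Complete intersections}\label{sec:CI}
Let $Y$ be a projective, geometrically integral and geometrically normal variety of
dimension $d\ge1$ over a field. We fix an embedding of $P=Y\times\P^1$ in a projective
space. For a subscheme $Z\subset P$ of length $n$, let $V(Z)$ be the space of $d$-tuples of
forms of degree $n+1$ which vanish on $Z$.

A subscheme of length at most $n+2$ imposes independent conditions on forms of degree
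$n+1$. So the spaces $V(Z)$ form a vector bundle on the Hilbert scheme, and the forms
vanishing on $Z$ embed $P\setminus Z$. They also generate the ideal sheaf of $Z$. Suppose
that $Z$ lies in the smooth locus of $P$ and is {\sl curvilinear}, that is, its geometric
tangent spaces have dimension at most one. Then a general member of $V(Z)$ cuts out on $P$
a smooth geometrically connected curve. Along $Z$ this follows from the Jacobian criterion,
and elsewhere from Bertini's theorem (cf.~\cite{AK}).

\subsection{Local divisibility}
In this subsection, $F$ is a finite extension of some $k_v$.

\begin{lem}\label{lem:open}
Let $\sG\to Q$ be a smooth projective family of geometrically connected curves over an
$F$-scheme of finite type, and let $\sL$ be a line bundle on $\sG$. Then the set of
$q\in Q(F)$ with $\sL_q\in M\Pic(\sG_q)$ is open.
\end{lem}
\begin{proof}
Write $\sL_q=\sO(M\Delta_1-M\Delta_2)$, with $\Delta_i$ effective of large degree $n_i$.
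The map $\Sym^{n_1}_Q\sG\times_Q\Sym^{n_2}_Q\sG\to\Pic_{\sG/Q}$ given by this formula is
smooth, because $M$ is invertible. Its pull-back along the section $\sL$ is a smooth
$Q$-scheme with an $F$-point above $q$. So it has $F$-points above a neighborhood of $q$.
\end{proof}

\begin{lem}\label{lem:local-curve}
Let $Y$ be a variety over $F$ as in \S~\ref{sec:CI} and let $U\subset Y$ be a smooth dense
open subset. Let $B$ be a finite \'etale $F$-scheme and let $b_0\colon B\to U$ be a morphism.
Let $\zeta_1,\ldots,\zeta_m\in Z_0(B)$ satisfy $(b_0)_*\zeta_i\in MZ_0(U)$. Then there is
$t_0\in\sO(B)$ such that the following hold for every $(b,t)\colon B\to U\times\A^1$
sufficiently close to $(b_0,t_0)$.
\begin{enumerate}
\item The map $(b,t)$ is a closed immersion. Let $Z\subset P$ be its image.
\item Every member of some nonempty open subset of $V(Z)$ cuts out a smooth geometrically
connected curve $\Gamma$ such that $\zeta_i\in M\Pic(\Gamma)$ for all $i$.
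\end{enumerate}
\end{lem}
\begin{proof}
Let $\theta$ generate the $F$-algebra $\sO(B)$. For $\epsilon\in F^\times$, the map
$(b_0,\epsilon\theta)$ is a closed immersion. Let $Z^\epsilon$ be its image, and let
$Z^\epsilon_\beta$ be the image of a point $\beta\in B$. If $x=b_0(\beta)$, then
$Z^\epsilon_\beta$ is defined in $\{x\}\times\A^1$ by the minimal polynomial of
$\epsilon\theta(\beta)$ over $F(x)$. These flat families extend to $\epsilon=0$. The limit
$Z^0$ is curvilinear, and $Z^0_\beta$ is the subscheme of $\{x\}\times\A^1$ of length
$[F(\beta):F(x)]$ supported at the origin.

Choose a member of $V(Z^0)$ which cuts out a smooth geometrically connected curve $\Gamma^0$.
On this curve,
\[
\sum_\beta\zeta_i(\beta)\,Z^0_\beta=((b_0)_*\zeta_i)\times\{0\}
\]
is divisible by $M$.

Let $H$ be the Hilbert scheme of a subscheme $Z\subset P$ together with subschemes
$Z_\beta\subset Z$, of the same lengths as above. Let $Q$ be the open subset of the vector
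bundle with fibers $V(Z)$ over $H$ where the tuple cuts out a smooth geometrically connected
curve. By Lemma~\ref{lem:open}, the classes $\sum_\beta\zeta_i(\beta)Z_\beta$ are divisible by
$M$ on a neighborhood of $\Gamma^0$ in $Q(F)$. The image of this neighborhood in $H(F)$ is
open, so it contains $(Z^\epsilon,(Z^\epsilon_\beta))$ for some $\epsilon\ne0$. We take
$t_0=\epsilon\theta$.
\end{proof}

The following consequence is a variant of \cite[Lemme~1.8]{Witt}.

\begin{cor}\label{cor:loc-const}
Let $U$ be a smooth quasi-projective geometrically integral variety over $F$. Then the map
$U(F)\to C_0(U)/M$ is locally constant.
\end{cor}
\begin{proof}
We can assume that $\dim U\ge1$, and we can replace $F$ by a finite purely inseparable
extension. Then $U$ has a geometrically normal projective compactification. Let $w\in U(F)$.
We apply Lemma~\ref{lem:local-curve} to two rational points which both map to $w$, with
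$\zeta_1$ their difference. For $w'$ near $w$, we get a curve $\Gamma$ on which a point above
$w'$ minus a point above $w$ is linearly equivalent to a divisor $M\Delta$. We move $\Delta$ so
that it lies above $U$, and push forward.
\end{proof}

\subsection{The global construction}\label{sec:setup}
We fix the following data. Let $Y$ be a smooth projective geometrically integral variety of
dimension $d\ge1$ over $k$. Let $U\subset Y$ be a dense affine open subset. Its complement $D$ is
a divisor, and we let $r$ be the number of geometric irreducible components of $D$. Let $S$ be a
nonempty finite set of places, containing the archimedean ones, such that $Y$ has a smooth
projective model $\sY$ over the ring $\sO_S$ of $S$-integers. Let $\sD$ be the closure of $D$ and
let $\sU=\sY\setminus\sD$. We embed $\sY\times\P^1$ in a projective space over $\sO_S$.

For a $k$-variety $V$, we set
\[
C_0(V;S,M)={\rm Ker}\Big(C_0(V)\to\bigoplus_{v\in S}C_0(V_v)/M\Big).
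\]
When $k$ is replaced by a finite extension, $S$ is replaced by the set of places above it.

Let $z_1,\ldots,z_m\in Z_0(U)$ have their classes in $C_0(U;S,M)$. We first replace them by cycles
which, at each $v\in S$, nearly cancel modulo $M$.

\begin{lem}\label{lem:collapse}
After a finite purely inseparable extension of $k$, there exist, for each $v\in S$, a finite
\'etale $k_v$-scheme $B^v$, a morphism $b^v\colon B^v\to U_v$ and cycles $\zeta^v_i\in Z_0(B^v)$
with the following properties.
\begin{enumerate}
\item $b^v_*\zeta^v_i\in MZ_0(U_v)$ for all $i$.
\item Let a neighborhood of each $b^v$ be given. Then there are a finite \'etale $k$-scheme $B$, a
morphism $b\colon B\to U$ and cycles $\zeta_i\in Z_0(B)$ with $b_*\zeta_i=z_i$ in $C_0(U)$,
together with isomorphisms $B_v\simeq B^v$ which take $\zeta_i$ to $\zeta^v_i$ and take $b$ into
the given neighborhood.
\end{enumerate}
\end{lem}
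\begin{proof}
For each pair $(i,v)$, the cycle $(z_i)_v$ is congruent modulo $MZ_0(U_v)$ to a finite sum of
relations $\varphi_*\divf(g)$. After a purely inseparable extension, the curves which occur are
smooth, and the points in the supports of the $z_i$ and of the $\divf(g)$ are separable.

We can also assume that all zeros and poles of each $g$ are simple. Indeed, write
$\divf(g)=\sum_j\epsilon_jc_j$ with $\epsilon_j=\pm1$, allowing repetitions. Let $g_j$ be the ratio
of general sections of $\sL(-c_j)$ and $\sL$, where $\sL$ has large degree. Then the functions $g_j$
and $g\prod_jg_j^{-\epsilon_j}$ have only simple separable zeros and poles, all lying above $U$.

Consider one of these relations, attached to $(i,v)$. Its curve and its map to $Y$ are defined over
a finite subextension of $k_v/k$. Viewing them over $k$, we get a smooth projective $k$-curve $C$ and
a morphism $\varphi\colon C\to Y$, such that the given curve is a connected component of $C_v$. For
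$w\in S$, let $g_w$ be the function on $C_w$ which is $g$ on this component (when $w=v$) and is $1$
on all other components.

Choose a line bundle of large degree on $C$. We can write $g_w=\sigma_w/\tau_w$, where $\sigma_w$
and $\tau_w$ are sections of this bundle on $C_w$ whose zero schemes $Z(\sigma_w)$ and $Z(\tau_w)$
are finite \'etale and lie above $U$. By weak approximation, there are sections $\sigma,\tau$ over
$k$ which are as close as we wish to $\sigma_w,\tau_w$ for all $w\in S$. By the implicit function
theorem, $Z(\sigma)_w$ is then isomorphic to $Z(\sigma_w)$, and their maps to $U_w$ are as close as
we wish. The same holds for $\tau$.

Let $B$ be the disjoint union of the supports of the $z_i$ and of all the schemes $Z(\sigma)$ and
$Z(\tau)$. Let
\[
\zeta_i=z_i-\sum\big([Z(\sigma)]-[Z(\tau)]\big),
\]
where the sum runs over the relations attached to $(i,v)$ for all $v\in S$. We define $B^w$, $b^w$ and
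$\zeta^w_i$ in the same way, using $\sigma_w$ and $\tau_w$. Then $b_*\zeta_i$ differs from $z_i$ by
relations. Moreover, $b^w_*\zeta^w_i$ is $(z_i)_w$ minus the sum of the relations attached to $(i,w)$,
so it is divisible by $M$.
\end{proof}

For $v\notin S$, we call a closed point of $U_v$ {\sl integral} if its closure in $\sY\otimes\sO_v$
does not meet $\sD$. The essential feature of the next result is that the bound in (1) does not depend
on the cycles.

\begin{prop}\label{prop:curve}
After a finite extension of $k$ of degree prime to $l$, there exist a smooth projective geometrically
connected curve $\Gamma$, a morphism $\rho\colon\Gamma\to Y$, and divisors $\zeta_1,\ldots,\zeta_m$ on
$\Gamma^\circ=\rho^{-1}(U)$ with the following properties.
\begin{enumerate}
\item $\Gamma\setminus\Gamma^\circ$ consists of at most $r$ closed points, all separable over $k$.
\item $\rho_*\zeta_i=z_i$ in $C_0(U)$.
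\item For $v\in S$, we have $\zeta_i\in M\Pic(\Gamma_v)$.
\item For $v\notin S$, each $\zeta_i$ is linearly equivalent on $\Gamma_v$ to a divisor whose points map
to integral points of $U_v$.
\end{enumerate}
\end{prop}
\begin{proof}
After a purely inseparable extension, $D_{\rm red}$ is geometrically reduced and
Lemma~\ref{lem:collapse} applies. For $v\in S$, Lemma~\ref{lem:local-curve} applied to $b^v$ gives a
function $t^v$ and a neighborhood of $(b^v,t^v)$, which we take to be a product. We choose
$(B,b,\zeta_i)$ as in Lemma~\ref{lem:collapse}(2), with $b$ in the first factor of this neighborhood for
every $v\in S$. Let $n$ be the degree of $B$. Let $S'$ be the finite set of places outside $S$ at which
some point of $b(B)_v$ is not integral.

We next arrange that the residue fields at $S'$ are large. Let $v\in S'$ have residue field $\kappa$.
Consider a curvilinear subscheme $Z'$ of length $n$ of the special fiber of $\sY\times\P^1$, over an
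extension of $\kappa$. Call a member of $V(Z')$ {\sl good} if the scheme it cuts out is smooth of
dimension one along $Z'$ and meets $\sD\times\P^1$ in a finite set. The good tuples form an open subset
of a vector bundle over a $\kappa$-scheme of finite type, and this subset is dense in every fiber. In
each fiber, its complement therefore lies in a hypersurface of bounded degree. So every such $Z'$ over a
sufficiently large finite extension of $\kappa$ has a good tuple over that extension.

By weak approximation for monic polynomials, $k$ has extensions of any large degree in which $S$ splits
completely and $S'$ is inert. We pass to one of degree prime to $l$. This does not change the local data
at $S$. We can thus assume that the residue fields at $S'$ are large in the above sense, and have more
than $n^2$ elements.

For $v\in S'$, the integral closure $\sO_{B,v}$ of $\sO_v$ in $\sO(B_v)$ is a product of monogenic
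$\sO_v$-algebras. We translate their generators so that the reductions of the minimal polynomials are
pairwise coprime. This gives a generator $t^v$ of $\sO_{B,v}$. Choose $t\in\sO(B)$ close to $t^v$ for all
$v\in S\cup S'$. Then $(b,t)$ embeds $B$ in $P=Y\times\P^1$, and we identify $B$ with its image $Z$. For
$v\in S$, Lemma~\ref{lem:local-curve} gives a nonempty open subset of $V(Z)\otimes k_v$ whose curves
satisfy (3).

Let $v\in S'$. Since $t$ generates $\sO_{B,v}$, the closure $\sZ$ of $Z_v$ in $\sY\times\P^1$ over
$\sO_v$ is $\Spec\sO_{B,v}$, and its special fiber is curvilinear. The integral members of
$V(Z)\otimes k_v$ which reduce to a given good tuple form a nonempty open subset. Let $\sG$ be the
$\sO_v$-scheme cut out by one of them, and suppose that its generic fiber is a smooth connected curve.
The scheme $\sG$ is a smooth relative curve along $\sZ$. So the closure $\ov\beta$ of a point
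$\beta\in Z_v$ is a Cartier divisor on $\sG$. For $j\gg0$, the line bundles $\sO_{\sG}(j)$ and
$\sO_{\sG}(j)(\ov\beta)$ have sections which vanish nowhere on the nonempty finite $\sO_v$-scheme
$\sG\cap(\sD\times\P^1)$. On the generic fiber, $\beta$ is linearly equivalent to the difference of their
divisors. Hence (4) holds at $v$. For $v\notin S\cup S'$, property (4) holds for the divisors $\zeta_i$
themselves.

Finally, let $D_j$ be an irreducible component of $D$. Consider the variety of pairs consisting of a
member of $V(Z)$ and a point of $D_j\times\P^1$ at which it vanishes. It is a vector bundle over
$D_j\times\P^1$, so it is integral. By Bertini's theorem, it is generically finite \'etale over $V(Z)$.
Hilbert's irreducibility theorem is compatible with weak approximation \cite[Lemma~3.4]{Geyer}. We can
therefore find a member of $V(Z)$ which lies in the above open subsets at $S\cup S'$, and which cuts out
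a smooth geometrically connected curve $\Gamma$ meeting each $D_j\times\P^1$ in a single separable closed
point. We let $\rho$ be the projection to $Y$.
\end{proof}

\section{Lifting 0-cycles to a Severi-Brauer scheme}\label{sec:lift}
We keep the data of \S~\ref{sec:setup}. Let $A$ be an Azumaya algebra of degree $l$ on $U$, with class
$\alpha\in\Br(U)$ and Severi-Brauer scheme $\pi\colon W\to U$. Let $W'\subset W$ be an open subset which
meets every fiber. We assume that $S$ is so large that $A$ extends to $\sU$. This section is devoted to
the proof of the following result.

\begin{thm}\label{thm:lift}
Let $N$ be a power of $l$ and let $M=lN$. Then the image of $C_0(U;S,M)$ in
\[
C_0(U)\big/\big(\pi_*C_0(W';S,N)+NC_0(U)\big)
\]
has order at most $l^r$.
\end{thm}

We first work on a curve. Let $\Gamma$ be a smooth projective geometrically connected curve over $k$,
with a morphism $\rho\colon\Gamma\to Y$. Assume that the complement of $\Gamma^\circ=\rho^{-1}(U)$ consists
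of at most $r$ separable closed points $e_j$. We call a closed point $x\in\Gamma^\circ_v$ {\sl split} if
$\rho^*\alpha$ vanishes in $\Br(k_v(x))$. A {\sl lift} of an \'etale divisor
$\Delta\subset\Gamma_v^\circ$ is a morphism $\Delta\to W'_v$ above $\rho$. Its {\sl class} is the image of
$[\Delta]$ in $C_0(W'_v)/N$.

Two openness properties will be used. First, if an \'etale divisor has a lift of class zero, then so do all
nearby divisors. This follows from the smoothness of $\pi$ and Corollary~\ref{cor:loc-const}. Second, for
finite $v$, the split points form an open subset of $\Gamma^\circ(\ov{k}_v)$. Indeed, if $x$ is split and
$x'$ is close to $x$, then the fiber of $W$ at $x'$ has a point over $k_v(x,x')$. By Krasner's lemma, this
field is purely inseparable over $k_v(x')$.

\subsection{The local step}
\begin{lem}\label{lem:local-section}
Let $v$ be a place of $k$ and let $\Delta$ be a divisor of sufficiently large degree on $\Gamma_v$,
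supported in $\Gamma^\circ_v$. Then there is $h\in L(M\Delta)$, with values at the points above the $e_j$
arbitrarily close to $1$, such that $\divf(h)+M\Delta$ is \'etale and has a lift of class zero.
\end{lem}
\begin{proof}
Choose a general $s\in L(\Delta)$ with value $1$ at the points above the $e_j$. Then
$\Delta_0=\divf(s)+\Delta$ is \'etale and lies in $\Gamma^\circ_v$. For each $x\in\Delta_0$, let $\tau$ be a
local parameter at $x$. Let $\varpi_x$ be a uniformizer of $k_v(x)$ if $v$ is finite, and let $\varpi_x=-1$
otherwise. By the Riemann-Roch theorem, there is $u\in L(M\Delta)$ such that $u/s^M$ has leading term
$-\varpi_x\tau^{-M}$ at every $x\in\Delta_0$. We put
\[
h=s^M+\epsilon^Mu,\qquad \epsilon\in k_v^\times\ \text{small}.
\]

In the coordinate $\xi=\tau/\epsilon$, the equation $h=0$ near $x$ tends to $\xi^M=\varpi_x$ as
$\epsilon\to0$. Hence $\divf(h)+M\Delta$ contains, for each $x$, a copy of the spectrum of the \'etale algebra
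$R_x=k_v(x)[\xi]/(\xi^M-\varpi_x)$, and this copy tends to $x$. By a degree count, it has no other points.

The algebra $R_x$ contains a field $F_x$, of degree $1$ or $l$ over $k_v(x)$, which splits $\alpha$ at $x$. If
$v$ is finite, or if $k_v(x)$ is real and $l=2$, we take $F_x=k_v(x)(\xi^N)$. In the remaining cases we take
$F_x=k_v(x)$. Choose $w_x\in W'(F_x)$ above $\rho(x)$. Since $\pi$ is smooth, the copy of $\Spec R_x$ has a lift
which tends to $w_x$ as $\epsilon\to0$. By Corollary~\ref{cor:loc-const}, for small $\epsilon$ its class is
$[R_x:F_x]$ times the class of $w_x\colon\Spec F_x\to W'_v$. This is zero because $N$ divides $[R_x:F_x]$.
\end{proof}

\subsection{The case of a curve}
\begin{prop}\label{prop:lift-curve}
Let $\zeta_1,\ldots,\zeta_m$ be divisors on $\Gamma^\circ$. Assume that each $\zeta_i$ lies in $M\Pic(\Gamma_v)$
for $v\in S$, and is linearly equivalent on $\Gamma_v$ to a divisor supported on split points for $v\notin S$.
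Then there is a subgroup of $\Z^m$ of index at most $l^r$ whose elements $(c_i)$ satisfy
\[
\sum_ic_i\,\rho_*\zeta_i\in\pi_*C_0(W';S,N)+MC_0(U).
\]
\end{prop}
\begin{proof}
Let $K_j=k(e_j)$ and let $\chi_j\in H^1(K_j,\Z/l)$ be the residue of $\rho^*\alpha$ at $e_j$. We fix a closed
point $o\in\Gamma^\circ$. We choose a finite set of places $T\supset S$ with the following properties. Over
$\sO_T$, the prime $l$ is invertible and $\Gamma$ has a smooth projective model $\sG$. The closures $\ov e_j$ are
\'etale, pairwise disjoint, and disjoint from the closures of $o$ and of the supports of the $\zeta_i$. The class
$\rho^*\alpha$ extends to $\sG\setminus\bigcup_j\ov e_j$, and $\chi_j$ is unramified on $\ov e_j$.

For $v\notin T$, we then have the following criterion.
\begin{enumerate}
\item[$(\star)$] A closed point of $\Gamma_v^\circ$ is split unless it specializes to a prime
$\mathfrak p\in\ov e_j$ with $\chi_j({\rm Frob}_{\mathfrak p})\ne0$.
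\end{enumerate}
Indeed, in all other cases $\rho^*\alpha$ has no residues on the henselization of $\sG$ at the specialization. By
purity, it extends to this regular henselian local ring, whose Brauer group is zero.

\smallskip
{\sl Step 1: the obstruction.}
For $v\in T$, we choose $f_{i,v}\in k_v(\Gamma)^\times$ as follows. If $v\in S$, the divisor
$\zeta_i+\divf(f_{i,v})$ is $M$ times a divisor on $\Gamma_v^\circ$. If $v\notin S$, it is supported on split
points. In both cases $f_{i,v}$ is a unit above the $e_j$. The values $f_{i,v}(e_j)$ for $v\in T$ define an id\`ele
$f_i(e_j)$ of $K_j$, whose components outside $T$ are $1$. Viewing $\chi_j$ as an id\`ele class character, we define
\[
\theta\colon\Z^m\to\bigoplus_j\Z/l,\qquad \theta(c)=\Big(\sum_ic_i\,\chi_j(f_i(e_j))\Big)_j.
\]
We shall show that ${\rm Ker}(\theta)$ has the required property. Fix $c\in{\rm Ker}(\theta)$, and set
$\zeta=\sum_ic_i\zeta_i$ and $f_v=\prod_if_{i,v}^{c_i}$.

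\smallskip
{\sl Step 2: local sections.}
For $v\in T$, we can write $\zeta+\divf(f_v)=\delta_v+M\Delta_v$. Here $\Delta_v$ is a divisor on $\Gamma_v^\circ$,
the divisor $\delta_v$ is effective and supported on split points, and $\delta_v=0$ if $v\in S$. Let $H$ be a large
multiple of $o$. We apply Lemma~\ref{lem:local-section} to $\Delta_v+H$ and get a function $h_v$. Let
$\sigma_v=f_vh_v$, so that $\sigma_v\in L(\zeta+MH)\otimes k_v$.

By the openness properties above, $\sigma_v$ has a neighborhood $\Sigma_v$ with the following property. For
$\sigma\in\Sigma_v$, all points of the divisor $\divf(\sigma)+\zeta+MH$ are split. If $v\in S$, this divisor is moreover
\'etale and has a lift of class zero. We take $h_v(e_j)$ so close to $1$ that it is an $l$-th power. Then $\chi_j$ kills
the id\`ele $\mathbf a_j$ whose components are $\sigma_v(e_j)$ above $T$ and $1$ elsewhere.

\smallskip
{\sl Step 3: values at the boundary.}
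Let $K$ be a finite Galois extension of $k$ which contains every $K_j$ and splits every $\chi_j$. Let $T_\infty$ be the
infinite set of places outside $T$ which split completely in $K$. We claim that there is $a_j\in K_j^\times$, arbitrarily
close to $\sigma_v(e_j)$ for all $v\in T$, with the following property. At the primes not above $T\cup T_\infty$, it is a
unit, except possibly for a simple zero at one prime $\mathfrak q_j$ with $\chi_j({\rm Frob}_{\mathfrak q_j})=0$.

Let $J$ be the closure, in the id\`ele class group of $K_j$, of the subgroup generated by the unit id\`eles supported outside
$T$ and by the local multiplicative groups above $T_\infty$. Take a unitary character which is trivial on $J$. Its composite
with the norm from $K$ is trivial at a set of primes of $K$ of density one, and hence it is trivial. It follows that $J$
contains the norms from $K$, so that $J$ is open of finite index.

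By the Chebotarev density theorem, there is a prime $\mathfrak q_j$ not above $T$, with uniformizer $\varpi$, such that
$\mathbf a_j\varpi\in J$. Since $\chi_j$ kills $J$ and $\mathbf a_j$, we have $\chi_j({\rm Frob}_{\mathfrak q_j})=0$. The
existence of $a_j$ now follows from the definition of $J$.

\smallskip
{\sl Step 4: a global section.}
Consider the affine space of all $\sigma\in L(\zeta+MH)$ with $\sigma(e_j)=a_j$ for every $j$. Since $H$ is large, restriction
of sections to $\bigcup_j\ov e_j$ is surjective on every fiber of $\sG$. So this affine space meets each $\Sigma_v$, provided
the approximation in Step~3 is good enough. For $v\notin T\cup T_\infty$, it contains a section which extends to
$\sG\otimes\sO_v$. By strong approximation away from $T_\infty$, it has a $k$-point $\sigma$ which lies in $\Sigma_v$ for all
$v\in T$ and is integral at all $v\notin T\cup T_\infty$.

The divisor $\Delta=\divf(\sigma)+\zeta+MH$ is effective and lies in $\Gamma^\circ$. It is \'etale because $S\neq\emptyset$. We
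check that all points of $\Delta_v$ are split, for every $v$. For $v\in T$, this holds by the choice of $\Sigma_v$. For
$v\in T_\infty$, every point of $\Gamma^\circ_v$ is split by $(\star)$. At the other places, the closure of $\Delta$ can meet
$\ov e_j$ only at $\mathfrak q_j$, and $(\star)$ applies again.

By the Albert-Brauer-Hasse-Noether theorem, the fiber of $W$ at each $x\in\Delta$ is a projective space over $k(x)$. By weak
approximation on these spaces, there is a morphism $\Delta\to W'$ above $\rho$ which is close to a lift of class zero at each
$v\in S$. By Corollary~\ref{cor:loc-const}, the image of $[\Delta]$ lies in $C_0(W';S,N)$. Its push-forward to $C_0(U)$ is
$\rho_*\Delta=\rho_*\zeta+M\rho_*H$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lift}}
The image in question is generated by the classes of cycles with integer coefficients. It suffices to show that any finitely many
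such cycles $z_1,\ldots,z_m$ generate a subgroup of order at most $l^r$. We apply Proposition~\ref{prop:curve} to them, over an
extension $k'/k$ of degree prime to $l$. The class $\alpha$ vanishes at integral points, because a henselian local ring with finite
residue field has trivial Brauer group. So Proposition~\ref{prop:lift-curve} applies over $k'$. For $c$ in a subgroup of $\Z^m$ of
index at most $l^r$, we obtain
\[
\Big(\sum_ic_iz_i\Big)_{k'}\in\pi_*C_0(W'_{k'};S,N)+NC_0(U_{k'}).
\]
Push-forward to $k$ preserves the local conditions and turns the left side into $[k':k]\sum_ic_iz_i$. Since $[k':k]$ is a unit in
$\Lambda$, the theorem follows.
\qed

\section{The finiteness theorems}\label{sec:final}
We now combine Theorem~\ref{thm:lift} with the towers of \S~\ref{sec:review}.

\subsection{Local results}\label{sec:local}
Let $X$ be a smooth projective variety over $k$ and let $N$ be a power of $l$. We need two known facts.

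First, the map $\CH_0(X_v)/N\to\CH_0(X_{\wh k_v})/N$ is injective. This follows by specialization, since $\wh k_v$ is a filtered
union of smooth $k_v$-algebras, each of which has a $k_v$-point.

Second, $\CH_0(X_{\wh k_v})/N$ is finite unless $v$ has residue characteristic $l$. For finite $v$, this is the theorem of Saito and
Sato \cite{SS} when there is a strictly semistable projective model. The general case follows from Gabber's alterations of degree prime
to $l$ \cite[Theorem~2.4]{IT}; see \cite{CT11}. For real $v$, it is due to Colliot-Th\'el\`ene and Ischebeck \cite{CTI}. For complex
$v$, it holds because $A_0$ is divisible.

\subsection{Proof of Theorem~\ref{thm:Intro-2}}
We can assume that $\dim X\ge1$. Let $x_0\in\CH_0(X)\otimes\Lambda$ have degree one, and let $\eta\in X(k(X))$ be the generic point. We set
\[
\delta=\eta-x_0\in A_0(X_{k(X)})\otimes\Lambda.
\]
An algebraic closure of $k(X)$ is $l$-free, so $\delta$ is a torsion class. It follows, as in \cite{BS}, that $A_0(X_F)$ is killed by a fixed
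nonzero integer for all fields $F\supset k$. Let $N_0$ be a power of $l$ which kills $A_0(X)\{l\}$. Since $A_0(X)$ is a direct summand of
$\CH_0(X)$, the map
\begin{equation}\label{eqn:inj}
A_0(X)\{l\}\to\CH_0(X)/N_0
\end{equation}
is injective.

By hypothesis, $\delta$ vanishes over the field $\Omega\supset k(X)$ of Lemma~\ref{lem:closure}. Hence it vanishes over the top of a tower, which
we take as in Lemma~\ref{lem:Gabber}. Choose a model $U_s\to\cdots\to U_0\subset X$. We arrange that the base $U_i$ of each Severi-Brauer step is open
in a smooth projective geometrically integral variety over a finite extension of $k$. Let $g\colon U_s\to X$ be the composite. We take $U_s$ so small
that the graph of $g$ equals $U_s\times x_0$ in the Chow group of $U_s\times X$ with coefficients in $\Lambda$. Restricting this identity to a closed
point $u\in U_s$ and pushing forward to $X$, we get
\begin{equation}\label{eqn:top}
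g_*[u]=[k(u):k]\,x_0\quad\text{in }\CH_0(X)\otimes\Lambda.
\end{equation}

Choose $S$ so large that Theorem~\ref{thm:lift} applies to every Severi-Brauer step, with the set of places above $S$. For a power $N\ge N_0$ of $l$, let
$I_i(N)$ be the image of $C_0(U_i;S,N)$ in $\CH_0(X)/N_0$. We show by descending induction on $i$ that $I_i(N)$ is finite for some $N$.

For $i=s$, it is contained in the cyclic group generated by $x_0$, by \eqref{eqn:top}. If $U_{i+1}\to U_i$ is a finite step, then
$I_i(N)\subset I_{i+1}(N)$ by Lemma~\ref{lem:basic}(1). If it is a Severi-Brauer step, then $I_i(lN)$ has finite image in
$(\CH_0(X)/N_0)/I_{i+1}(N)$ by Theorem~\ref{thm:lift}. This completes the induction.

We now use the case $i=0$, together with Lemma~\ref{lem:basic}(3), the injectivity of \eqref{eqn:inj} and the first fact of \S~\ref{sec:local}. We find
that, for some power $N$ of $l$, the map
\begin{equation}\label{eqn:final}
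A_0(X)\{l\}\to\bigoplus_{v\in S}\CH_0(X_{\wh k_v})/N
\end{equation}
has finite kernel. This proves the first assertion.

Suppose that $A_0(X_{\wh k_v})\{l\}$ is finite for all $v$ of residue characteristic $l$. As $A_0(X_{\wh k_v})$ is a torsion group, $\CH_0(X_{\wh k_v})/N$
is then finite at these places. It is finite at the other places by \S~\ref{sec:local}. So the target of \eqref{eqn:final} is finite, and hence so is
$A_0(X)\{l\}$.
\qed

\subsection{Applications}
\begin{proof}[Proof of Theorem~\ref{thm:Intro-1}]
By Theorem~\ref{thm:dim-one}, the hypotheses of Theorem~\ref{thm:Intro-2} hold for every prime $l\neq{\rm char}(k)$. We have seen that $A_0(X)$ has finite
exponent, so it is the direct sum of finitely many primary components. Parts (2) and (3) follow at once. For (1), we note that a global field of
characteristic $p$ has no place of residue characteristic $l\ne p$.
\end{proof}

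\begin{proof}[Proof of Corollary~\ref{cor:Intro-3}]
We first check that $A_0(X)$ is $2$-primary. For this purpose, we define $C_0$ with coefficients in $\Z[1/2]$. Lemma~\ref{lem:basic} remains valid. A smooth
quadric of positive dimension becomes rational over an extension of degree at most two. Over an infinite field, the degree map on $C_0$ of each of its dense open
subsets is therefore an isomorphism.

Let $V'\to U$ be a dense open subset of a quadric bundle. After shrinking $U$, it has a section over a finite flat cover of degree at most two. By
Lemma~\ref{lem:basic}(1), we get a degree-preserving homomorphism $C_0(U)\to C_0(V')$, and it is surjective as in the proof of
Proposition~\ref{prop:fibration}. By induction on the length of the chain, $A_0(X)\otimes\Z[1/2]=0$.

Smooth quadrics of positive dimension are homogeneous under special orthogonal groups, so Theorem~\ref{thm:Intro-1} applies to $X$. Case (1) follows from
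Theorem~\ref{thm:Intro-1}(1). In case (2), the theorem of Koll\'ar and Szab\'o \cite{KS} says that $A_0(X_{\wh k_v})=0$ for all $v\mid2$. We conclude by
Theorem~\ref{thm:Intro-1}(3).
\end{proof}

\end{document}
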